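# The spaces $B(\ell_p)$, $1<p<\infty$, $p\neq 2$, are all isomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arias–Farmer and Kiwerski–Tomaszewski showed that, for fixed $p\le q$, the space of operators from a separable $\mathcal L_p$-space into a separable $\mathcal L_q$-space complemented in its bidual is isomorphic to $\mathfrak L(\ell_p,\ell_q)$. We show that, apart from the cases $p=1$ and $p=q=2$, its isomorphism class does not depend on $p$ and $q$ either: it is Johnson's universal space $C_\infty$. This gives a complete classification for $1\le p\le q<\infty$. We also remove the $\mathcal L_p$ hypothesis and obtain results for $p>q$. The main step is that, for $2<q<\infty$, every finite-dimensional normed space is almost isometrically complemented in $\mathfrak L(\ell_2,\ell_q)$. It follows that $B(\ell_p)$ is not a Grothendieck space for $1<p<\infty$, $p\ne2$, and that $\ell_p\widehat\otimes\ell_r$ has no finite cotype for $1<p<2$ and $1<r<\infty$.

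## 1. Introduction

Scalars are real; the complex case is treated in Remark 11. We write $\mathfrak L(X,Y)$ for the bounded operators, $B(X)=\mathfrak L(X,X)$, $\widehat\otimes$ for the projective tensor product, and $\approx$ for isomorphism of Banach spaces. All $\mathcal L_p$-spaces are infinite-dimensional, $L_p=L_p[0,1]$, and $p'$ is the conjugate exponent.

Write $X\prec_c Y$ if there are operators $J:X\to Y$ and $\Pi:Y\to X$ with $\Pi J=\mathrm{id}_X$ and $\|J\|\|\Pi\|\le c$. Write $X\prec Y$ if this holds for some $c$, and $X\prec_{1+}Y$ if it holds for every $c>1$. If $X_0\prec_c X$ and $Y_0\prec_d Y$, then $\mathfrak L(X_0,Y_0)\prec_{cd}\mathfrak L(X,Y)$ and $X_0\widehat\otimes Y_0\prec_{cd}X\widehat\otimes Y$.

### Previous results

Let $X$ be a separable $\mathcal L_p$-space and $Y$ a separable $\mathcal L_q$-space. Arias and Farmer [AF, Theorem 2.1] proved that $\mathfrak L(X,Y)\approx\mathfrak L(\ell_p,\ell_q)$ for $1<p\le q<\infty$. The Hilbertian case of their argument was already known to Haagerup. Kiwerski and Tomaszewski [KT, Theorem A] proved that, for $1\le p\le q<\infty$,

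$$\mathfrak L(X,Y)\approx\mathfrak L(\ell_p,\ell_q)\iff Y\text{ is complemented in }Y^{**},$$

and that this fails for $p>q$. These results compare spaces with the same exponents. To my knowledge, no isomorphism between spaces $\mathfrak L(\ell_p,\ell_q)$ with different exponents was known, other than the one given by taking adjoints.

Let $(G_n)$ be a sequence of finite-dimensional spaces that is Banach–Mazur dense in every dimension, with each term repeated infinitely often. Put

$$C_\infty=\Big(\bigoplus_nG_n\Big)_{\ell_\infty}.$$

Johnson [J] showed that the dual of every separable Banach space is complemented in $C_\infty$.

### New results

**Theorem A.** *Let $X$ be a separable $\mathcal L_p$-space, and let $Y$ be a separable $\mathcal L_q$-space complemented in its bidual (this is automatic for $1<q<\infty$).*

1. *If $1\le p\le q<\infty$, then*
$$\mathfrak L(X,Y)\approx\begin{cases}\ell_\infty(\ell_q)&\text{if }p=1,\\ B(\ell_2)&\text{if }p=q=2,\\ C_\infty&\text{otherwise.}\end{cases}$$
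*The spaces $\ell_\infty(\ell_q)$ $(1\le q<\infty)$, $B(\ell_2)$ and $C_\infty$ are pairwise non-isomorphic.*

2. *If $1<q<p<\infty$, then $\mathfrak L(X,Y)\approx C_\infty$ if and only if either $q>2$ and $X\not\approx\ell_p$, or $p<2$ and $Y\not\approx\ell_q$.*

For example, $B(\ell_3)\approx B(\ell_4)\approx\mathfrak L(\ell_2,\ell_5)\approx\mathfrak L(L_7,L_6)$. For $1<p,q<\infty$ we get $\mathfrak L(L_p,L_q)\approx C_\infty$ exactly when $p<2$ or $q>2$.

The $\mathcal L_p$ hypothesis is not needed for the isomorphism with $C_\infty$.

**Theorem B.** *Let $X,Y$ be separable Banach spaces with $X_0\prec X$ and $Y_0\prec Y$, where $(X_0,Y_0)$ is one of the following pairs:*

- *(a) $(\ell_p,\ell_q)$ with $1<p\le q<\infty$ and $(p,q)\ne(2,2)$;*
- *(b) $(C[0,1],\ell_q)$ with $2<q<\infty$;*
- *(c) $(\ell_p,L_1)$ with $1<p<2$.*

*Then $\mathfrak L(X,Y)\approx C_\infty$ if and only if $Y$ is complemented in $Y^{**}$. Moreover, $d_{\rm BM}(B(\ell_p),C_\infty)\le81$ for every $p\in(1,\infty)\setminus\{2\}$.*

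Thus $B(X)\approx C_\infty$ for every separable reflexive $X$ containing a complemented $\ell_p$ with $p\ne2$. This includes the Schatten classes $S_p$ with $1<p<\infty$, $p\neq2$.

Both theorems rest on a finite-dimensional result. On a finite probability space, $L_2(\nu)$ and $L_\infty(\nu)$ are the same vector space, so the composition below makes sense.

**Theorem C.** *Let $2<q<\infty$, let $F$ be a finite-dimensional normed space, and let $\varepsilon>0$. There are a probability measure $\nu$ on a finite set, an integer $N$, and linear maps*

$$J:F\to\mathfrak L(L_2(\nu),\ell_q^N),\qquad \Pi:\mathfrak L(L_\infty(\nu),\ell_q^N)\to F$$

*with $\Pi J=\mathrm{id}_F$ and $\|J\|\|\Pi\|\le1+\varepsilon$. In particular, $F\prec_{1+\varepsilon}\mathfrak L(L_p(\nu),\ell_q^N)$ for all $2\le p\le\infty$.*

**Corollary D.**

1. *For $p\in(1,\infty)\setminus\{2\}$, the space $B(\ell_p)$ contains a complemented copy of the dual of every separable Banach space. In particular, it is not a Grothendieck space.*
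2. *For $1<p<2$ and $1<r<\infty$, the spaces $\ell_p\widehat\otimes\ell_r$ and $L_p\widehat\otimes L_r$ have no finite cotype.*

Part 1 answers the questions of Beanland, Kania and Laustsen [BKL, Section 3] on whether $B(\ell_p)$, and more generally $B(X)$ for super-reflexive $X$, is a Grothendieck space. Pfitzner [Pf] proved that $B(\ell_2)$ is one. The earlier reflexive counterexamples in [K, BKL] are not super-reflexive.

Part 2 answers a question of Pisier, recorded in [BNR, Introduction]. In the other direction, Pisier [P] proved that $L_p\widehat\otimes L_r$ has cotype $\max(p,r)$ for $2\le p,r<\infty$, extending Tomczak-Jaegermann's theorem for $p=r=2$ [TJ].

**Plan.** Section 3 proves Theorem C with $\ell_q^N$ replaced by a suitable subspace of $\ell_q^n$. Section 4, the main part, passes from that subspace to a full $\ell_q^N$. Section 5 deduces the other results.

## 2. Two standard lemmas

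In Sections 2–4 all spaces are finite-dimensional and $2<q<\infty$ is fixed. The first lemma is the usual tensorization device (cf. [B]). The second is a discrete form of the Stein–Tomas argument [T].

**Lemma 1.** *Let $2\le r<\infty$, let $H$ and $E_a$ be Hilbert spaces, and let $W=(W_a):H\to(\bigoplus_aE_a)_{\ell_r}$ be linear. For every finite probability space and $h\in L_2(\nu;H)$,*

$$\sum_a\|W_ah\|_{L_2(\nu;E_a)}^r\le\|W\|^r\|h\|^r .$$

*Thus tensoring $W$ with the identity of a Hilbert space does not increase its norm.*

*Proof.* By the triangle inequality in $\ell_{r/2}$,

$$\Big\|\Big(\int\|W_ah\|^2d\nu\Big)_a\Big\|_{r/2}\le\int\|Wh\|^2d\nu\le\|W\|^2\|h\|^2.\qquad\square$$

**Lemma 2.** *Let $(\phi_a)$ be unit vectors in a Hilbert space $H$. Suppose that $\|\sum x_a\phi_a\|^2\le b\sum x_a^2$ for all scalars $x_a$, and that $|\langle\phi_a,\phi_{a'}\rangle|\le\beta$ for $a\ne a'$. Then, for $2<r<\infty$, the map $Wh=(\langle h,\phi_a\rangle)_a$ satisfies*

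$$\|W:H\to\ell_r\|^2\le1+b^{2/r}\beta^{1-2/r}.$$

*Proof.* Write the Gram matrix as $WW^*=I+\Gamma$. Since $b\ge1$, we have $\|\Gamma\|_{2\to2}\le b$. Also $\|\Gamma\|_{1\to\infty}\le\beta$. Both bounds hold over $\mathbb C$, so Riesz–Thorin gives $\|\Gamma\|_{r'\to r}\le b^{2/r}\beta^{1-2/r}$. Finally, $\|W\|^2=\|WW^*\|_{r'\to r}$ and $\|I\|_{r'\to r}=1$. $\square$

## 3. Operators into a subspace of $\ell_q^n$

**Proposition 3.** *Given $F$ and $\varepsilon>0$, there are a finite probability space $(D,\sigma)$, a subspace $Z$ of some $\ell_q^n$, and linear maps*

$$J_0:F\to\mathfrak L(L_2(\sigma),Z),\qquad\Pi_0:\mathfrak L(L_\infty(\sigma),Z)\to F$$

*with $\Pi_0J_0=\mathrm{id}_F$ and $\|J_0\|\|\Pi_0\|\le1+\varepsilon$.*

*Proof.* Up to an arbitrarily small distortion, we may assume $F\subset\ell_\infty^L$.

Let $D=(\mathbb F_2^d\times\mathbb F_2^d)^L$, with uniform measure $\sigma$ and characters $\chi_1,\dots,\chi_m$, where $m=|D|$. For $t=(t_l',t_l'')_{l\le L}\in D$ put

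$$\phi_{l,a}(t)=(-1)^{t_l'\cdot t_l''}\chi_a(t).$$

For each $l$, the functions $(\phi_{l,a})_{a\le m}$ form an orthonormal basis and take values $\pm1$. All Fourier coefficients of $(-1)^{t'\cdot t''}$ on $\mathbb F_2^d\times\mathbb F_2^d$ have modulus $2^{-d}$. Hence $|\langle\phi_{l,a},\phi_{l',a'}\rangle|\le4^{-d}$ for $l\ne l'$. By Lemma 2 with $b=L$, the norm of

$$W:L_2(\sigma)\to\ell_q^{Lm},\qquad Wy=(\langle y,\phi_{l,a}\rangle)_{l,a},$$

is at most $1+o(1)$ as $d\to\infty$.

Define

$$Z=\big\{(\langle\xi_l,\phi_{l,a}\rangle)_{l,a}\ :\ \xi=(\xi_1,\dots,\xi_L)\text{ is a function from }D\text{ to }F\big\}\subset\ell_q^{Lm}.$$

For $x\in F$ put $(J_0x)y=(x_l\langle y,\phi_{l,a}\rangle)_{l,a}$. This vector lies in $Z$, as one sees by taking $\xi(t)=y(t)x$. Clearly $\|J_0\|\le\|W\|$.

For $U:L_\infty(\sigma)\to Z$ put

$$(\Pi_0U)_l=\frac1m\sum_a(U\phi_{l,a})_{l,a}.$$

Then $\|\Pi_0U\|_\infty\le\|U\|$ and $\Pi_0J_0x=x$.

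It remains to check that $\Pi_0U\in F$. Since each $(\phi_{l,a})_a$ is a basis, there are unique linear maps $U_l$ on $L_2(\sigma)$ with $Uy=(\langle U_ly,\phi_{l,a}\rangle)_{l,a}$. Then $(\Pi_0U)_l=\operatorname{tr}(U_l)/m$. If $\alpha\in\mathbb R^L$ annihilates $F$, then $\sum\alpha_lU_l=0$ by the definition of $Z$. Taking traces shows that $\alpha$ annihilates $\Pi_0U$. $\square$

## 4. Removing the subspace

**Proposition 4.** *Let $Z\subset\ell_q^n$, let $(D,\sigma)$ be a finite probability space, and let $0<\varepsilon<1$. There are a finite probability space with measure $\tau$, an integer $N$, and linear maps*

$$J_1:\mathfrak L(L_2(\sigma),Z)\to\mathfrak L(L_2(\sigma\otimes\tau),\ell_q^N),$$

$$\Pi_1:\mathfrak L(L_\infty(\sigma\otimes\tau),\ell_q^N)\to\mathfrak L(L_\infty(\sigma),Z)$$

*with $\Pi_1J_1U=U$ for all $U$, and $\|J_1\|\|\Pi_1\|\le(1+2\varepsilon)^2$.*

Theorem C follows by taking $J=J_1J_0$ and $\Pi=\Pi_0\Pi_1$, with $\varepsilon$ small.

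Here is the idea. We reweight a discrete cube so that a vector $w$ of normalized sums is forced to lie close to $Z$. Measured in $\ell_q$, this changes the Fourier coefficients of the measure by $O(\theta^2)$, for a small parameter $\theta$. Linear functions of $w$ have Fourier coefficients of size $\theta$. On a product of about $\theta^{-q}$ cubes, the first effect is still negligible, while the second reproduces the norm of $Z$.

### 4.1. The measure

Put $E=L_2(\sigma)$. We write $|\cdot|$ for the norm of $E$ and for the Euclidean norm of $\mathbb R^n$. Let $P$ be the orthogonal projection of $\mathbb R^n$ onto $Z$, and let $P^\perp=I-P$. Fix an even smooth probability density on $\mathbb R^n$ with covariance $I$, supported in a ball $\{|x|\le K\}$.

We use two parameters, $\eta\in(0,1)$ and $s\in\mathbb N$. **The symbols $O(\cdot)$ and $o(\cdot)$, and the phrase "for large $s$", refer to $s\to\infty$ with $\eta$ fixed.** Put

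$$\theta=s^{1/q-1/2},$$

so that $\theta\to0$.

Let $\varphi_\eta$ be the density of the image of the fixed distribution under $P+\eta P^\perp$. Let $\rho=\varphi_\eta/\gamma$, where $\gamma$ is the standard Gaussian density. Then $\rho$ is even, non-negative, smooth and compactly supported.

Let $\Omega=\{-1,1\}^{[n]\times[s]}$, with uniform probability $du$. Define $w:\Omega\to\mathbb R^n$ and a probability measure $\mu$ on $\Omega$ by

$$w_i(u)=s^{-1/2}\sum_{j=1}^su_{ij},\qquad d\mu=c_s^{-1}\rho(w)\,du,\qquad c_s=\int\rho(w)\,du.$$

The central limit theorem, applied to the functions $\rho(x)$ and $x_ix_{i'}\rho(x)$, gives $c_s\to1$ and

$$\Sigma:=\int ww^{\mathsf T}d\mu\longrightarrow P+\eta^2P^\perp. \tag{1}$$

On the support of $\mu$ we have

$$|w|\le K,\qquad|P^\perp w|\le\eta K. \tag{2}$$

Let $\mathcal A$ be the family of subsets of $[n]\times[s]$, and let $\chi_A(u)=\prod_{(i,j)\in A}u_{ij}$. For a scalar or $E$-valued function $h$ on $\Omega$ put

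$$Rh(A)=\int h\chi_A\,d\mu,\qquad\|Rh\|_r=\Big(\sum_{A\in\mathcal A}|Rh(A)|^r\Big)^{1/r}.$$

We write $\|h\|$ for the $L_2(\mu)$-norm.

**Lemma 5.**

1. *$\beta:=\big(\sum_{A\ne\emptyset}|R1(A)|^q\big)^{1/q}=O(\theta^2)$.*
2. *$\|R\langle z,w\rangle\|_q\le(1+o(1))\,\theta\,\|z\|_q$, uniformly in $z\in Z$.*
3. *For each $2<r<\infty$, $\|Rh\|_r\le(1+o(1))\|h\|$, uniformly in scalar or $E$-valued $h$.*

*Proof.* We first show that, for fixed $f\in C_c^\infty(\mathbb R^n)$,

$$\Big(\sum_{|A|\ge2}\Big|\int f(w)\chi_A\,du\Big|^q\Big)^{1/q}=O(\theta^2). \tag{3}$$

For $\xi\in\mathbb R^n$ and $e=(i,j)$ put $t_e=\xi_i/\sqrt s$. Then

$$\exp(\mathrm i\langle\xi,w\rangle)=\prod_e(\cos t_e+\mathrm iu_e\sin t_e).$$

We have $|\cos t|^q+|\sin t|^q\le1$. Summing over the pairs contained in $A$ therefore gives

$$\sum_{|A|\ge2}\ \prod_{e\in A}|\sin t_e|^q\prod_{e\notin A}|\cos t_e|^q\le\Big(\sum_e|t_e|^q\Big)^2=\theta^{2q}\|\xi\|_q^{2q}.$$

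Write $f(x)=\int g(\xi)\exp(\mathrm i\langle\xi,x\rangle)\,d\xi$ with $g$ a Schwartz function. By the triangle inequality, the left side of (3) is at most $\theta^2\int|g(\xi)|\,\|\xi\|_q^2\,d\xi$. This proves (3).

Since $\rho$ is even, $R1(A)=0$ when $|A|=1$. So part 1 follows from (3) with $f=\rho$.

For part 2, the coefficient at $\emptyset$ vanishes by parity. By symmetry in $j$, the coefficient at $\{(i,j)\}$ is $s^{-1/2}(\Sigma z)_i$. The coefficients with $|A|=1$ therefore have $\ell_q$-norm $\theta\|\Sigma z\|_q$. By (3), applied to the functions $x_i\rho(x)$, the remaining coefficients have $\ell_q$-norm $O(\theta^2)\|z\|_q$. Now use (1).

For part 3, apply Lemma 2 to the unit vectors $\chi_A\in L_2(\mu)$. We may take $b=\|\rho\|_\infty/c_s=O(1)$, and distinct characters have inner product at most $\beta=o(1)$ in modulus. Lemma 1 gives the $E$-valued case. $\square$

### 4.2. An inequality on one cube

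The next lemma says that a function on which $R$ nearly attains its norm is close to a multiple of a character.

**Lemma 6.** *There is $c=c(q)>0$ such that the following holds for large $s$. For every $h\in L_2(\mu;E)$ with $\|h\|=1$, there are $A_0\in\mathcal A$ and $y\in E$ such that $|y|\le1$, $\delta:=\|h-y\chi_{A_0}\|\le1$, and*

$$\|Rh\|_q^q+c\delta^2\le M:=1+2^q\beta^q. \tag{4}$$

*In particular, $\|Rh\|_q^q\le M\|h\|^q$ for all scalar or $E$-valued $h$.*

*Proof.* Put $r=(q+2)/2$. Choose $\delta_0\in(0,1)$ with $4^q\delta_0^{q-2}\le\frac12$. Define $c\in(0,\frac12)$ by

$$1-2c=(1-\delta_0^2)^{(q-r)/2}.$$

Let $A_0$ maximize $|Rh(A)|$. Put $y=Rh(A_0)$ and $g=h-y\chi_{A_0}$. Then $\delta^2=\|g\|^2=1-|y|^2$.

Suppose first that $\delta\le\delta_0$. For $A\ne A_0$ we have $Rh(A)=y\,R1(A\triangle A_0)+Rg(A)$. By Lemma 5(3), $\|Rg\|_q\le2\delta$ for large $s$. Hence

$$\|Rh\|_q^q\le|y|^q+(\beta+2\delta)^q\le1-\delta^2+2^q\beta^q+4^q\delta^q\le M-\tfrac12\delta^2.$$

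If $\delta>\delta_0$, then Lemma 5(3) gives, for large $s$,

$$\|Rh\|_q^q\le|y|^{q-r}\|Rh\|_r^r\le(1-2c)(1+o(1))\le1-c\le M-c\delta^2.\qquad\square$$

For $U\in\mathfrak L(E,Z)$ and $h\in L_2(\mu;E)$, let $\langle Uh,w\rangle$ denote the scalar function $u\mapsto\langle U(h(u)),w(u)\rangle$.

**Lemma 7.** *There is $\kappa=\kappa(q,n,K,\varepsilon)>0$, independent of $\eta$, such that for large $s$, all $U\in\mathfrak L(E,Z)$ with $\|U\|\le1$, and all $h\in L_2(\mu;E)$,*

$$\|R\langle Uh,w\rangle\|_q^q+\kappa\|Rh\|_q^q\le\big(\kappa+(1+\varepsilon)\theta^q\big)\|h\|^q. \tag{5}$$

*Proof.* Let $\|h\|=1$, and write $h=y\chi_{A_0}+g$ as in Lemma 6.

Multiplication by $\chi_{A_0}$ only permutes the coefficients. So by Lemma 5(2), the contribution of $y\chi_{A_0}$ to $\|R\langle Uh,w\rangle\|_q$ is at most $(1+o(1))\theta$. By (2), $\|\langle Ug,w\rangle\|\le K\sqrt n\,\delta$. Using Lemma 5(3), we obtain

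$$\|R\langle Uh,w\rangle\|_q\le(1+o(1))\theta+2K\sqrt n\,\delta.$$

Choose $\kappa_1=\kappa_1(q,\varepsilon)$ such that $(a+b)^q\le(1+\varepsilon/2)a^q+\kappa_1b^q$ for all $a,b\ge0$. Put $\kappa=\kappa_1(2K\sqrt n)^q/c$. Since $\delta^q\le\delta^2$, inequality (4) gives

$$\begin{aligned}\|R\langle Uh,w\rangle\|_q^q&\le(1+\varepsilon/2+o(1))\theta^q+\kappa c\delta^2\\&\le(1+\varepsilon/2+o(1))\theta^q+\kappa\big(1+2^q\beta^q-\|Rh\|_q^q\big).\end{aligned}$$

Finally, $\beta^q=O(\theta^{2q})=o(\theta^q)$ by Lemma 5(1). All these estimates are uniform in $U$ and $h$. $\square$

Because $\kappa$ does not depend on $\eta$, we may now fix, in this order,

$$\lambda=(\kappa/\varepsilon)^{1/q},\qquad\eta=\min\Big\{\frac12,\frac{\varepsilon}{K\lambda}\Big\}.$$

Only $s$ remains free. Put $k=\lceil(\lambda/\theta)^q\rceil$. Then

$$k\theta^q\ge\lambda^q,\qquad k\theta^q\to\lambda^q,\qquad1\le M^k\le\exp(2^qk\beta^q)\to1. \tag{6}$$

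### 4.3. The embedding $J_1$

Let $\tau=\mu^k$ on $\Omega^k$, with variables $u^1,\dots,u^k$, and put $w^l=w(u^l)$. For $\mathbf A=(A_1,\dots,A_k)\in\mathcal A^k$ put $\chi_{\mathbf A}=\prod_l\chi_{A_l}(u^l)$. Identify $L_2(\sigma\otimes\tau)$ with $L_2(\tau;E)$, and take $\ell_q^N=\ell_q([k]\times\mathcal A^k)$. Define

$$\big((J_1U)h\big)(l,\mathbf A)=\int\langle Uh,w^l\rangle\,\chi_{\mathbf A}\,d\tau.$$

We claim that

$$\|J_1\|\le(1+o(1))(1+2\varepsilon)^{1/q}\lambda. \tag{7}$$

For a scalar or $E$-valued function $f$ on $\Omega^k$ and $0\le l\le k$, put

$$N_l(f)=\sum_{A_1,\dots,A_l}\Big\|\int f\,\prod_{j\le l}\chi_{A_j}(u^j)\,d\mu(u^1)\cdots d\mu(u^l)\Big\|_{L_2(\mu^{k-l})}^q.$$

Thus $N_0(f)=\|f\|_{L_2(\tau)}^q$. Lemmas 6 and 1, applied in the variable $u^l$, give

$$N_l(f)\le M\,N_{l-1}(f). \tag{8}$$

Let $\|U\|\le1$ and $\|h\|_{L_2(\tau;E)}=1$, and put $f_l=\langle Uh,w^l\rangle$. Inequality (5) bounds the norm of the linear map

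$$g\mapsto\big(R\langle Ug,w\rangle,\ \kappa^{1/q}Rg\big)$$

from $L_2(\mu;E)$ into an $\ell_q$-sum of Hilbert spaces. By Lemma 1, the same bound holds for functions that also depend on $u^{l+1},\dots,u^k$.

Apply this bound, in the variable $u^l$, to each coefficient of $h$ with respect to $u^1,\dots,u^{l-1}$. Taking those coefficients commutes with the map $h\mapsto\langle Uh,w^l\rangle$. Summing over $A_1,\dots,A_{l-1}$, we get

$$N_l(f_l)+\kappa N_l(h)\le\big(\kappa+(1+\varepsilon)\theta^q\big)N_{l-1}(h).$$

Now sum over $l$. The terms containing $\kappa$ telescope, and $N_{l-1}(h)\le M^k$ by (8). Hence

$$\sum_{l=1}^kN_l(f_l)\le\kappa+(1+\varepsilon)k\theta^qM^k.$$

Using (8) once more,

$$\|(J_1U)h\|_q^q=\sum_{l=1}^kN_k(f_l)\le M^k\big(\kappa+(1+\varepsilon)k\theta^qM^k\big).$$

By (6) and $\kappa=\varepsilon\lambda^q$, the right side tends to $(1+2\varepsilon)\lambda^q$. This proves (7).

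### 4.4. The left inverse $\Pi_1$

Let $T\in\mathfrak L(L_\infty(\sigma\otimes\tau),\ell_q^N)$ and $y\in L_\infty(\sigma)$. Define $\Lambda(T,y)\in\mathbb R^n$, bilinearly in $(T,y)$, by

$$\langle\Lambda(T,y),a\rangle=\frac1{k|\mathcal A|^k}\sum_{l,\mathbf A}T\big[y\otimes\langle a,w^l\rangle\chi_{\mathbf A}\big](l,\mathbf A)\qquad(a\in\mathbb R^n). \tag{9}$$

We establish three properties of $\Lambda$.

*It recovers $U$.* If $T=J_1U$, then, since $\chi_{\mathbf A}^2=1$, every summand in (9) equals $\int\langle Uy,w\rangle\langle a,w\rangle\,d\mu$. So

$$\Lambda(J_1U,y)=\Sigma Uy. \tag{10}$$

*Its values are close to $Z$.* If $a\perp Z$, then $|\langle a,w^l\rangle|\le\eta K|a|$ almost everywhere, by (2). Bounding each summand in (9) separately gives

$$|P^\perp\Lambda(T,y)|\le\eta K\|T\|\|y\|_\infty\le\frac\varepsilon\lambda\|T\|\|y\|_\infty. \tag{11}$$

*It is small in $\ell_q^n$.* Let $\mathbf A^{lij}$ be obtained from $\mathbf A$ by replacing $A_l$ with $A_l\triangle\{(i,j)\}$. This operation is an involution of $\mathcal A^k$, and

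$$\langle a,w^l\rangle\chi_{\mathbf A}=s^{-1/2}\sum_{i,j}a_i\,\chi_{\mathbf A^{lij}}.$$

Substituting this in (9) and reindexing, we get

$$\langle\Lambda(T,y),a\rangle=\frac1{|\mathcal A|^k}\sum_{\mathbf B\in\mathcal A^k}\ \frac1{k\sqrt s}\sum_{l,i,j}a_i\,T[y\otimes\chi_{\mathbf B}](l,\mathbf B^{lij}).$$

For fixed $\mathbf B$, the $kns$ coordinates $(l,\mathbf B^{lij})$ are distinct. By Hölder's inequality, the sum over $l,i,j$ has modulus at most $(ks)^{1/q'}\|a\|_{q'}\|T\|\|y\|_\infty$. By (6),

$$\frac{(ks)^{1/q'}}{k\sqrt s}=\frac1{k^{1/q}\theta}\le\frac1\lambda .$$

Therefore

$$\|\Lambda(T,y)\|_q\le\lambda^{-1}\|T\|\|y\|_\infty. \tag{12}$$

By (1), the map $S=P\Sigma|_Z:Z\to Z$ tends to the identity. For large $s$, define

$$(\Pi_1T)y=S^{-1}P\Lambda(T,y).$$

By (10), $\Pi_1J_1U=U$. Since $P\Lambda=\Lambda-P^\perp\Lambda$ and $\|\cdot\|_q\le|\cdot|$, estimates (11) and (12) give

$$\|\Pi_1\|\le(1+o(1))\frac{1+\varepsilon}\lambda.$$

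Together with (7), this yields $\|J_1\|\|\Pi_1\|\le(1+2\varepsilon)^2$ for large $s$. Proposition 4 and Theorem C are proved. $\square$

## 5. The infinite-dimensional results

**Lemma 8.**

1. *(Johnson [J].) If $V$ is separable, then $V^*\prec_{1+}C_\infty$.*
2. *If $W\prec_cC_\infty$ and $C_\infty\prec_cW$, then $d_{\rm BM}(W,C_\infty)\le(1+2c)^4$.*
3. *If $V$ has finite cotype, then $C_\infty\not\prec V^*$.*
4. *If $Y$ is separable and complemented in $Y^{**}$, then $Y\prec V^*$ for some separable $V$.*

*Proof.* 1. Let $V_n$ be increasing finite-dimensional subspaces of $V$ with dense union. Restriction maps $V^*$ contractively into $(\bigoplus V_n^*)_{\ell_\infty}$. The pointwise limit along a free ultrafilter is a contractive left inverse. Also $(\bigoplus V_n^*)_{\ell_\infty}\prec_{1+}C_\infty$ by the choice of $(G_n)$.

2. This is Pełczyński's decomposition method, with the constants of [KT, Section 3.2]. There it is shown that if $X\prec_cY$, then $Y$ is $(1+2c)$-isomorphic to $X\oplus_\infty X'$ for some $X'$. Put $a=1+2c$, and write $\approx_a$ for $a$-isomorphism and $\cong$ for isometry. With all sums taken in the $\ell_\infty$ sense, there are spaces $W'$ and $W''$ such that

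$$\begin{aligned}C_\infty&\cong\ell_\infty(C_\infty)\approx_a\ell_\infty(W\oplus W')\cong W\oplus\ell_\infty(W\oplus W')\approx_aW\oplus C_\infty\\&\approx_aC_\infty\oplus W''\oplus C_\infty\cong C_\infty\oplus W''\approx_aW.\end{aligned}$$

3. Otherwise $\ell_1\prec V^*$ by part 1, so $\ell_\infty\prec V^{**}$. But $V^{**}$ has finite cotype, by local reflexivity.

4. We use the theorem of Heinrich–Mankiewicz and Sims–Yost ([SY]; see also [Ab]). It states that, for a Banach space $G$ and a separable subspace $W\subset G^*$, there are a separable subspace $V\subset G$ and a linear Hahn–Banach extension operator $\Phi:V^*\to G^*$ whose range contains $W$.

Take $G=Y^*$ and $W=Y$. Then $\Phi(y|_V)=y$ for all $y\in Y$. Composing $\Phi$ with a projection of $Y^{**}$ onto $Y$ gives a left inverse of $y\mapsto y|_V$. $\square$

We will also use the standard consequence of Khintchine's inequality that, for $1<p<\infty$,

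$$\ell_2^m\prec_{c_p}\ell_p^{2^m},\quad\text{with }c_p\text{ independent of }m. \tag{13}$$

**Lemma 9.** *For each pair in Theorem B, $C_\infty\prec\mathfrak L(X_0,Y_0)$. For $p\in(1,\infty)\setminus\{2\}$, $C_\infty\prec_{1+}B(\ell_p)$.*

*Proof.* (a) Since $\mathfrak L(\ell_p,\ell_q)\cong\mathfrak L(\ell_{q'},\ell_{p'})$, we may assume $q>2$. By Theorem C,

$$G_n\prec_c\mathfrak L(\ell_p^{m_n},\ell_q^{N_n})$$

for suitable $m_n,N_n$, with $c$ independent of $n$. If $p\ge2$, any $c>1$ will do. If $p<2$, we also use (13).

Since $p\le q$, the norm of a block-diagonal operator $\ell_p\to\ell_q$ is the supremum of the norms of its blocks. Passing from an operator to its diagonal blocks is contractive. Hence

$$C_\infty\prec_c\Big(\bigoplus_n\mathfrak L(\ell_p^{m_n},\ell_q^{N_n})\Big)_{\ell_\infty}\prec_1\mathfrak L(\ell_p,\ell_q).$$

This also proves the last assertion of the lemma.

(b) and (c). Let $q>2$. Apply Theorem C to each $G_n$. We obtain a finite set $D_n$ with a probability $\nu_n$ of full support, an integer $N_n$, and maps $J^{(n)},\Pi^{(n)}$ of norms at most $1$ and $2$ respectively.

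The product $\Delta=\prod_n(D_n\times\{-1,1\})$ is a Cantor set. Denote its coordinates by $(t_n,\epsilon_n)$, and let $\nu$ be the product measure, with uniform measure on the signs. This measure is non-atomic.

The maps $I_nh=\epsilon_nh(t_n)$ are isometries $L_\infty(\nu_n)\to C(\Delta)$. They are also isometries $L_2(\nu_n)\to L_2(\nu)$ with mutually orthogonal ranges. Write $\ell_q=(\bigoplus\ell_q^{N_n})_{\ell_q}$, with coordinate projections $P_n$. Define

$$J:C_\infty\to\mathfrak L(L_2(\nu),\ell_q),\qquad(Jx)f=\big((J^{(n)}x_n)I_n^*f\big)_n,$$

$$\Pi:\mathfrak L(C(\Delta),\ell_q)\to C_\infty,\qquad\Pi T=\big(\Pi^{(n)}(P_nTI_n)\big)_n.$$

Then $\|J\|\le1$ because $q\ge2$, and $\|\Pi\|\le2$. Moreover, $\Pi\big((Jx)|_{C(\Delta)}\big)=x$.

So the identity of $C_\infty$ factors through the restriction map $\mathfrak L(L_2(\nu),\ell_q)\to\mathfrak L(C(\Delta),\ell_q)$. After taking adjoints of the operators, this restriction map is the composition

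$$\mathfrak L(\ell_{q'},L_2(\nu))\to\mathfrak L(\ell_{q'},L_1(\nu))\to\mathfrak L(\ell_{q'},C(\Delta)^*).$$

Since $C(\Delta)\prec C[0,1]$ and $L_1(\nu)\cong L_1$, both (b) and (c) follow. $\square$

**Proof of Theorem B.** Suppose that $Y$ is complemented in $Y^{**}$, and take $V$ from Lemma 8(4). By Lemma 9 and Lemma 8(1),

$$C_\infty\prec\mathfrak L(X_0,Y_0)\prec\mathfrak L(X,Y)\prec\mathfrak L(X,V^*)\cong(X\widehat\otimes V)^*\prec C_\infty.$$

Lemma 8(2) gives $\mathfrak L(X,Y)\approx C_\infty$.

Conversely, $Y\prec\mathfrak L(X,Y)$ and $C_\infty$ is a dual space. A complemented subspace of a dual space is complemented in its bidual.

Finally, $C_\infty\prec_{1+}B(\ell_p)\cong(\ell_p\widehat\otimes\ell_{p'})^*\prec_{1+}C_\infty$. So Lemma 8(2) gives the bound $3^4=81$. $\square$

**Proof of Theorem A.** Recall from [LP, LR] that, for $1<p<\infty$, a separable $\mathcal L_p$-space $X$ satisfies $\ell_p\prec X\prec L_p$, and that $X^*$ is an $\mathcal L_{p'}$-space.

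*Part 1.* For $p=1$, [KT, Theorem A] gives $\mathfrak L(X,Y)\approx\mathfrak L(\ell_1,\ell_q)\cong\ell_\infty(\ell_q)$. For $p=q=2$, both $X$ and $Y$ are isomorphic to $\ell_2$. All other cases follow from Theorem B(a).

The spaces $\ell_\infty(\ell_q)$ are pairwise non-isomorphic, by Cembranos and Mendoza [CM]. They are Banach lattices, whereas $B(\ell_2)$ is not isomorphic to a complemented subspace of a Banach lattice, by Gordon and Lewis [GL]. Since $B(\ell_2)\prec C_\infty$, neither $B(\ell_2)$ nor $C_\infty$ is isomorphic to any $\ell_\infty(\ell_q)$. Lastly, $\ell_2\widehat\otimes\ell_2$ has cotype $2$ [TJ], so $B(\ell_2)\not\approx C_\infty$ by Lemma 8(3).

*Part 2.* There are three cases.

*Case $2<q<p$.* Suppose $X\not\approx\ell_p$. By Johnson and Odell [JO], a separable $\mathcal L_p$-space containing no copy of $\ell_2$ is isomorphic to $\ell_p$, so $X$ contains $\ell_2$. By Kadec and Pełczyński [KP], every copy of $\ell_2$ in $L_p$, $p>2$, is complemented. Thus $\ell_2\prec X$, and Theorem B applies with the pair $(\ell_2,\ell_q)$.

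Suppose instead that $X\approx\ell_p$. Every $T:\ell_p\to Y$ is the norm limit of its compositions with the basis projections. Otherwise there would be a normalized block sequence $(x_i)$ with $\|Tx_i\|\ge\delta>0$. Cotype $q$ of $Y$ would then give $\delta m^{1/q}\le C\|T\|m^{1/p}$ for all $m$, which is impossible. So $\mathfrak L(X,Y)$ is separable, and hence not isomorphic to $C_\infty$.

*Case $q<p<2$.* Apply the previous case to $\mathfrak L(Y^*,X^*)\cong\mathfrak L(X,Y)$.

*Case $q\le2\le p$.* Here $\mathfrak L(X,Y)\prec(L_p\widehat\otimes L_{q'})^*$, and $L_p\widehat\otimes L_{q'}$ has finite cotype by Pisier's theorem [P]. Lemma 8(3) gives $\mathfrak L(X,Y)\not\approx C_\infty$. $\square$

**Proof of Corollary D.** The first assertion of part 1 follows from Lemma 8(1) and Lemma 9. The Grothendieck property passes to complemented subspaces, and $\ell_1=c_0^*$ fails it.

For part 2, apply Theorem C with $F=\ell_1^d$ and $q=p'$, and dualize. This gives $\ell_\infty^d\prec_2\ell_p^N\widehat\otimes\ell_2^m$ for some $m,N$. By (13), $\ell_p\widehat\otimes\ell_r$ contains the spaces $\ell_\infty^d$ uniformly, so it has no finite cotype. It is complemented in $L_p\widehat\otimes L_r$. $\square$

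**Remark 10.** In [KT, Section 7.2] it is asked whether, for $p>q$, the space $\mathfrak L(X,Y)$ must be isomorphic to $\mathfrak L(L_p,L_q)$ or to $\mathfrak L(\ell_p,\ell_q)$. The answer is no. Let $2<q<p$. As shown above, $\mathfrak L(\ell_p,L_q)$ is separable, whereas $\mathfrak L(L_p,L_q)\approx C_\infty$. Also $\ell_2\prec\mathfrak L(\ell_p,L_q)$. On the other hand, $\mathfrak L(\ell_p,\ell_q)$ consists of compact operators, so its dual is $\ell_p\widehat\otimes\ell_{q'}$. By [AF, Section 4], this dual contains $\ell_r$ only if $1/r\in\{1/p,\,1/q',\,1/p+1/q'\}$, which excludes $r=2$. We do not classify the spaces with $p>q$ that are not isomorphic to $C_\infty$.

**Remark 11 (complex scalars).** Let $F$ be complex, and take $J,\Pi$ from Theorem C for its underlying real space. For real matrices $T_1,T_2$ put

$$J_{\mathbb C}x=\tfrac12\big(Jx-\mathrm iJ(\mathrm ix)\big),\qquad\Pi_{\mathbb C}(T_1+\mathrm iT_2)=\Pi T_1+\mathrm i\,\Pi T_2.$$

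These maps are complex-linear, $\Pi_{\mathbb C}J_{\mathbb C}=\mathrm{id}_F$, and each norm increases by a factor of at most $2$. So Theorem C holds over $\mathbb C$ with constant $4+\varepsilon$. The proofs of Theorem B and Corollary D then apply unchanged, with a larger absolute constant in place of $81$.
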